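\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Qbar}{\bar{\Q}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ev}{ev}

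\begin{document}

\title[Approximation of Algebraic Points by Orbits of Arithmetic Groups]{Approximation of Algebraic Points by Orbits of Arithmetic Groups: an Extension of Results by Roth and Bugeaud}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an arithmetic lattice acting on a symmetric space of rank one with base point $o$, let $\rho$ be the visual metric on the boundary, and let $\xi,\eta$ be algebraic boundary points. We prove that for every $\epsilon>0$, only finitely many $\gamma\in\Gamma$ satisfy $0<\rho(\xi,\gamma\eta)<e^{-(1+\epsilon)d(o,\gamma o)}$. The exponent is optimal. This solves, for arithmetic lattices, the problem of extending Roth's theorem to Patterson's theory of approximation by orbits. Cocompact lattices, whose boundaries have no rational points, are included. The result follows from a theorem valid in every rank: two non-divergent diagonal trajectories of algebraic points in $\Gamma\backslash G(\R)$ cannot come exponentially close at large times unless they lie on the same weak stable leaf. We also show that the elements of $\Gamma$ that follow such a trajectory have homogeneous Zariski closure, and we determine the growth of every polynomial along them. The proofs combine the Subspace Theorem with an argument from invariant theory.
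\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In all that follows, $\Qbar$ is the algebraic closure of $\Q$ in $\C$ and $\A=\Qbar\cap\R$. We fix a connected semisimple algebraic group $G\subseteq\SL_N$ over $\Q$ and a subgroup $\Gamma$ of $G(\Q)$ commensurable with $G(\Z)$. Real vector spaces, including the space of $N\times N$ matrices, carry a Euclidean norm $\Vert\cdot\Vert$ with distance function $\dist$. A \emph{rational representation} is a finite-dimensional algebraic representation defined over $\Q$.

Roth \cite{Ro} proved in 1955 that if $\xi$ is algebraic and $\epsilon>0$, then only finitely many rationals $p/q$ satisfy $0<|\xi-p/q|<q^{-2-\epsilon}$. The rationals, together with $\infty$, form a single orbit of $\SL_2(\Z)$ on the boundary of the hyperbolic plane. In 1976, Patterson \cite{Pa} began the study of approximation by the orbits of other discrete groups. His theory now contains analogues of the theorems of Dirichlet, Khintchine and Jarn\'ik, and a theory of extremal measures; see \cite{BGSV,FSU}.

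To describe it, suppose that $G$ has real rank one. The symmetric space $X$ of $G(\R)$ is then a real, complex, quaternionic or octonionic hyperbolic space. We scale its metric $d$ so that the maximal curvature is $-1$. Since $G(\R)$ may have compact factors, the groups $\Gamma$ give all arithmetic lattices of rank one up to commensurability. Fix $o\in X$. The Gromov product $(x|y)_o=\frac12(d(o,x)+d(o,y)-d(x,y))$ extends continuously to the boundary $\partial X$, and
$$\rho(\xi,\eta):=e^{-(\xi|\eta)_o}$$
is the visual metric. In the ball model of real hyperbolic space with centre $o$, it equals $\frac12\Vert\xi-\eta\Vert$. Dirichlet's theorem takes the following form \cite[Theorem~3.1]{FSU}:

\begin{theorem}[Patterson, Fishman--Simmons--Urba\'nski]\label{thm:Dirichlet}
Let $\xi,\eta\in\partial X$ and assume that $\xi$ is not a parabolic fixed point of $\Gamma$. There is $C>0$ such that $\rho(\xi,\gamma\eta)\le Ce^{-d(o,\gamma o)}$ for infinitely many $\gamma\in\Gamma$.
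\end{theorem}

Roth's theorem suggests that this exponent cannot be improved for algebraic points. We use the following notion:

\begin{definition}\label{def:algebraic}
Let $B$ be a minimal parabolic subgroup of $G$ over $\A$. A point of $G(\R)/B(\R)$ is called algebraic if it has a representative in $G(\A)$.
\end{definition}

In rank one, $G(\R)/B(\R)=\partial X$. For the modular group and the Bianchi groups, the algebraic points are those of $\mathbb P^1(\A)$ and $\mathbb P^1(\Qbar)$ respectively. Our first main result is:

\begin{theorem}\label{thm:Roth}
Assume that $G$ has real rank one. Let $\xi,\eta\in\partial X$ be algebraic and let $\epsilon>0$. Then only finitely many $\gamma\in\Gamma$ satisfy
\begin{equation}\label{eq:Roth}
0<\rho(\xi,\gamma\eta)<e^{-(\xi|\gamma o)_o-\epsilon d(o,\gamma o)}.
\end{equation}
In particular, only finitely many satisfy $0<\rho(\xi,\gamma\eta)<e^{-(1+\epsilon)d(o,\gamma o)}$.
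\end{theorem}

The last assertion follows from the first because $(\xi|\gamma o)_o\le d(o,\gamma o)$. For $\Gamma=\SL_2(\Z)$ and $\eta=\infty$, it is Roth's theorem. For $\Gamma=\SL_2(\Z[i])$ and complex algebraic numbers $\xi,\eta$ of arbitrary degrees, it says that
$$0<\left|\xi-\frac{a\eta+b}{c\eta+d}\right|<\max\{|a|,|b|,|c|,|d|\}^{-2-\epsilon}$$
has finitely many solutions in Gaussian integers with $ad-bc=1$.

We deduce Theorem~\ref{thm:Roth} from a statement that holds in every rank. Let $G$ be arbitrary again, let $T\subseteq B$ be a maximal $\A$-split torus, and let $\fa=\Lie T(\R)$. Since $\A$ is real closed, $T$ remains maximal split and $B$ remains minimal over $\R$. Let $\fa^+$ be the closed Weyl chamber consisting of those $H$ for which $\exp(-tH)p\exp(tH)$ stays bounded as $t\to+\infty$ for every $p\in B(\R)$.

\begin{definition}\label{def:semistable}
Let $g\in G(\A)$ and $H\in\fa^+$. The pair $(g,H)$ is called semistable if there is no rational representation $V$ of $G$ with a non-zero $v\in V(\Q)$ such that $\exp(-tH)g^{-1}v\to0$ as $t\to+\infty$.
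\end{definition}

\begin{remark}\label{rem:semistable}
Suppose that there are $t_n\to\infty$ and $\gamma_n\in\Gamma$ such that $k_n=\exp(-t_nH)g^{-1}\gamma_n$ has norm $e^{o(t_n)}$. Then $(g,H)$ is semistable. Indeed, $\Gamma v$ lies in a lattice, so $\Vert\exp(-t_nH)g^{-1}v\Vert=\Vert k_n\gamma_n^{-1}v\Vert\ge e^{-o(t_n)}$, whereas a vector that tends to $0$ under a diagonalizable flow does so exponentially fast. Thus $(g,H)$ is semistable whenever the trajectory $\Gamma g\exp(tH)$ does not diverge in $\Gamma\backslash G(\R)$. If $\Gamma$ is cocompact, every pair is semistable.
\end{remark}

\begin{theorem}\label{thm:separation}
Let $g,h\in G(\A)$ and let $\cC\subseteq\fa^+$ be a closed cone such that $(g,H)$ is semistable for every $H\in\cC$. Let $Z$ be a closed subvariety of $G$ over $\A$ with $BZB=Z$. Let $\Omega\subset G(\R)$ be compact and let $\epsilon>0$. Then there is $\tau_0$ with the following property. If $\gamma\in\Gamma$, $H\in\cC$ and $H'\in\fa^+$ satisfy
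$$\tau:=\Vert H\Vert+\Vert H'\Vert\ge\tau_0\quad\text{and}\quad k:=\exp(-H)g^{-1}\gamma h\exp(H')\in\Omega,$$
then either $k\in Z(\R)$ or $\dist(k,Z(\R))\ge e^{-\epsilon\tau}$.
\end{theorem}

Here $k$ is the displacement from $\Gamma g\exp(H)$ to $\Gamma h\exp(H')$, and $Z$ may be any Schubert variety. Liouville's inequality gives the same conclusion only with a fixed constant in place of $\epsilon$. The main example is as follows. Let $a_t=\exp(tH_0)$ with $(g,H_0)$ semistable, and let $Z$ be the parabolic subgroup $P$ of elements $p$ for which $a_{-t}pa_t$ stays bounded as $t\to+\infty$. If $\Gamma ga_t$ and $\Gamma ha_s$ are within $e^{-\epsilon(t+s)}$ of each other, where $t,s\ge0$ and $t+s$ is large, then $h\in\Gamma gP(\R)$. In other words, the two trajectories lie on the same weak stable leaf.

Our third theorem describes the elements of $\Gamma$ that follow a single trajectory. It is a counterpart of the Skolem--Mahler--Lech theorem and of the growth theorem for non-degenerate linear recurrences \cite{Ev}.

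\begin{theorem}\label{thm:Zariski}
Let $(g,H)$ be semistable with $H\ne0$, and write $a_t=\exp(tH)$. There are $g'\in G(\A)$ and a $\Q$-subgroup $M$ of $G$, which is the identity component of the stabilizer of a rational vector in a rational representation, such that $a_{-t}g^{-1}g'a_t\to1$ as $t\to+\infty$ and $g'a_tg'^{-1}\in M(\R)$ for all $t$. Moreover, for every compact $\Omega\subset G(\R)$, the set
$$\cR=\{\gamma\in\Gamma:\ \gamma\in ga_t\Omega\ \text{for some}\ t\ge0\}$$
has the following properties:
\begin{itemize}
\item[(i)] $\cR$ is contained in finitely many cosets $M\gamma_0$ with $\gamma_0\in\Gamma$.
\item[(ii)] Every infinite subset of $\cR\cap M\gamma_0$ is Zariski dense in $M\gamma_0$.
\item[(iii)] Let $f$ be a polynomial over $\Qbar$ in the matrix entries that does not vanish identically on $M\gamma_0$. There is $\kappa\in\R$ such that $|f(\gamma)|=e^{(\kappa+o(1))t}$ for $\gamma\in\Gamma\cap M\gamma_0\cap ga_t\Omega$ as $t\to+\infty$.
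\end{itemize}
\end{theorem}

\begin{remark}\label{rem:convergents}
Let $G=\SL_2$ and let $\xi=g\infty$ be algebraic of degree at least $3$, with convergents $p_n/q_n$. A $\Q$-torus cannot fix $\xi$, and a vector fixed by a Borel subgroup is fixed by $G$. Hence $M=G$. For suitable $\Omega$, the set $\cR$ contains the matrices of determinant one with columns $(p_n,q_n)$ and $\pm(p_{n-1},q_{n-1})$. So (ii) shows, for instance, that $p_n=q_{n-1}$ holds only finitely often. This is the theorem of Adamczewski and Bugeaud on palindromic continued fractions \cite{AB2}.
\end{remark}

Theorem~\ref{thm:separation} has the following two consequences in higher rank. For $\alpha\in\R^m$ and $t\ge0$, consider the lattice that governs simultaneous approximation to $\alpha$:
$$\Lambda_\alpha(t):=\{(e^{-mt}q,\ e^{t}(p-q\alpha)):\ q\in\Z,\ p\in\Z^m\}\subset\R^{m+1}.$$

\begin{corollary}\label{cor:vectors}
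Let $\alpha,\beta\in\A^m$ with $1,\alpha_1,\ldots,\alpha_m$ linearly independent over $\Q$, and let $\epsilon>0$. Assume that there are $t,s\ge0$ with $t+s$ arbitrarily large such that $\Lambda_\alpha(t)=k\Lambda_\beta(s)$ for some matrix $k$ with $\Vert k-1\Vert<e^{-\epsilon(t+s)}$. Then $[1:\alpha]$ and $[1:\beta]$ lie in the same orbit of $\SL_{m+1}(\Z)$.
\end{corollary}

\begin{corollary}\label{cor:products}
Assume that $\Gamma$ is cocompact and that the symmetric space of $G(\R)$ is a product of rank one spaces $(X_i,d_i)$, $1\le i\le m$, with base points $o_i$ and visual metrics $\rho_i$. Let $\xi,\eta$ be algebraic points of $G(\R)/B(\R)=\prod_i\partial X_i$ and let $\epsilon>0$. Then only finitely many $\gamma\in\Gamma$ satisfy
$$0<\rho_i(\xi_i,\gamma\eta_i)<e^{-(1+\epsilon)d_i(o_i,\gamma o_i)}\quad\text{for}\ 1\le i\le m.$$
\end{corollary}

Our results are ineffective, and they need arithmeticity. We do not know whether Theorem~\ref{thm:Roth} holds for the non-arithmetic Hecke groups.

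We now compare these statements with earlier work. When $\eta$ is parabolic, Theorem~\ref{thm:Roth} concerns approximation by rational points on a flag variety, for which theorems of Roth type are due to de Saxc\'e \cite{dS}. For $\SL_2(\Z)$, Theorems~\ref{thm:Roth} and~\ref{thm:separation} are geometric forms of results on continued fractions. Bugeaud \cite{Bu}, building on \cite{AB1}, excluded long repetitions in the expansion of one algebraic number of degree at least three, and Lin \cite{Li} treated long blocks common to two expansions. For other Fuchsian and Kleinian groups, the closest results known to us concern repetitions along a single ray. These are \cite{Go} for Hurwitz continued fractions, and \cite{Si,TSG} for simple geodesics on arithmetic surfaces, compact ones included.

Like Bugeaud, we apply the Subspace Theorem to the entries of $\gamma$, and in our case also to their products. For $2\times2$ matrices the resulting linear relations can be examined one at a time, but this is not feasible for a general group. Our main step, Proposition~\ref{prop:key}, shows that the exceptional subspace is invariant under a flow asymptotic to the given one. The use of filtrations and semistability in Section~\ref{sec:Subspace} comes from Faltings and W\"ustholz \cite{FW}, and its dynamical form from \cite{BdS,dS}. Groups similar to $M$ were attached to Roth's inequality by Fujimori \cite{Fu}.

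\section{Two applications of the Subspace Theorem}\label{sec:Subspace}

We use Schmidt's theorem in its original form \cite[Chapter~VI]{Sc}.

\begin{theorem}[Schmidt]\label{thm:Subspace}
Let $r\ge2$, let $f_1,\ldots,f_r$ be linearly independent linear forms in $r$ variables over $\Qbar$, and let $\delta>0$. The non-zero $v\in\Z^r$ with $|f_1(v)\cdots f_r(v)|<\Vert v\Vert^{-\delta}$ lie in finitely many proper subspaces of $\Q^r$.
\end{theorem}

In this section, $V$ is a finite-dimensional $\Q$-vector space with a lattice $V(\Z)$. We fix a one-parameter group $b_t$ of automorphisms of $V(\R)$ that is diagonal in some basis of $V(\A)$. An \emph{eigenform of weight $\kappa$} is a linear form $f$ over $\Qbar$ satisfying $f(b_tv)=e^{\kappa t}f(v)$. For a $\Q$-subspace $W$ of dimension $r\ge1$, let $\omega_W$ be a rational generator of $\bigwedge^rW$, and put
$$e(W):=\lim_{t\to+\infty}\frac1t\log\Vert b_{-t}\omega_W\Vert.$$
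Let $F_\kappa$ be the space of linear forms on $W$ spanned over $\Qbar$ by the restrictions of the eigenforms of weight at most $\kappa$. For a linear form $f$ over $\Qbar$ that is non-zero on $W$, let $\kappa_W(f)$ be the least $\kappa$ such that $f|_W\in F_\kappa$.

We say that a sequence of vectors \emph{fills} $W$ if each of its infinite subsequences spans $W$. Every sequence in $V$ has a subsequence that fills some subspace: take one whose span has the least possible dimension. This way of handling the exceptional subspaces is used in \cite[Section~3]{KMN}.

\begin{proposition}\label{prop:growth}
Let $(v_n)$ be a sequence in $V(\Z)\setminus\{0\}$ that fills $W$, and let $t_n\to+\infty$. Assume that $\Vert b_{-t_n}v_n\Vert\le e^{o(t_n)}$. Then $e(W)\le0$. If $e(W)=0$, then every linear form $f$ over $\Qbar$ that is non-zero on $W$ satisfies
$$|f(v_n)|=e^{(\kappa_W(f)+o(1))t_n}.$$
\end{proposition}

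\begin{proof}
Let $r=\dim W$. Call a basis $f_1,\ldots,f_r$ of the space of linear forms on $W$ over $\Qbar$ \emph{adapted} if it contains a basis of every $F_\kappa$. Every non-zero form belongs to an adapted basis. The sum $\sum_i\kappa_W(f_i)$ takes the same value $\sigma$ on all adapted bases, and it is at least $\sigma$ on every basis.

Fix a basis of eigenforms on $V$. By choosing among them in order of increasing weight, we obtain $r$ of them, of total weight $\sigma$, that restrict to an adapted basis. So $\sigma$ is the least total weight of $r$ of these eigenforms whose exterior product does not vanish at $\omega_W$. Expanding $b_{-t}\omega_W$ in the dual basis gives $e(W)=-\sigma$.

Let $f_1,\ldots,f_r$ be adapted. An eigenform $\ell$ of weight $\kappa$ satisfies $\ell(v_n)=e^{\kappa t_n}\ell(b_{-t_n}v_n)$. Therefore
\begin{equation}\label{eq:upper}
|f_i(v_n)|\ll e^{\kappa_W(f_i)t_n}\Vert b_{-t_n}v_n\Vert\le e^{(\kappa_W(f_i)+o(1))t_n}\quad\text{for}\ 1\le i\le r.
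\end{equation}
On the other hand, we claim that
\begin{equation}\label{eq:lower}
|f_1(v_n)\cdots f_r(v_n)|\ge e^{-o(t_n)}.
\end{equation}
This is clear if $r=1$. If $r\ge2$, a proper subspace of $W$ contains $v_n$ for only finitely many $n$. So Theorem~\ref{thm:Subspace}, applied to $W\cap V(\Z)$, shows that for each $\delta>0$ the product is $\gg\Vert v_n\Vert^{-\delta}$ for large $n$. Since $\log\Vert v_n\Vert=O(t_n)$, this proves \eqref{eq:lower}.

From \eqref{eq:upper} and \eqref{eq:lower} we get $\sigma\ge0$. If $\sigma=0$, each upper bound in \eqref{eq:upper} must be attained up to a factor $e^{o(t_n)}$.
\end{proof}

The next statement is known (see \cite{BdS}), and follows quickly from the above.

\begin{proposition}\label{prop:minimum}
Assume that $e(W)\ge0$ for every non-zero $\Q$-subspace $W$ of $V$. Then every non-zero vector of $b_{-t}V(\Z)$ has norm at least $e^{-o(t)}$, uniformly as $t\to+\infty$.
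\end{proposition}

\begin{proof}
Otherwise there are $\delta>0$, $t_n\to\infty$ and non-zero $v_n\in V(\Z)$ with $\Vert b_{-t_n}v_n\Vert\le e^{-\delta t_n}$. We may assume that $(v_n)$ fills a subspace $W$. By Proposition~\ref{prop:growth} we have $e(W)=0$, and $|f(v_n)|=e^{(\kappa_W(f)+o(1))t_n}$ for every $f$ that is non-zero on $W$. This contradicts the first inequality in \eqref{eq:upper}.
\end{proof}

\section{The Main Technical Results Behind Theorem~\ref{thm:separation} and Theorem~\ref{thm:Zariski}}\label{sec:technical}

\subsection{The setting}\label{subsec:setting}
The results of this section will be applied both to $G$ and to $G\times G$, so we let $L$ be any connected semisimple group over $\Q$. An \emph{algebraic flow} in $L$ is a one-parameter subgroup $b=(b_t)$ of $S(\R)$, where $S\subseteq L$ is a torus that is defined and split over $\A$. The trivial flow is allowed. In every rational representation $V$ of $L$, such a flow is diagonal in a basis of $V(\A)$.

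We call $b$ \emph{semistable} if $b_{-t}v$ does not tend to $0$ as $t\to+\infty$ for any non-zero rational vector $v$ in any rational representation of $L$. Thus $(g,H)$ is semistable exactly when the flow $g\exp(tH)g^{-1}$ is. If $b$ is semistable, then $e(W)\ge0$ for every non-zero $\Q$-subspace $W$ of every rational representation. In particular, Proposition~\ref{prop:minimum} applies.

Let $U_b$ be the unipotent subgroup of $L$ whose Lie algebra is the sum of the eigenspaces contracted by $\Ad(b_{-t})$ as $t\to+\infty$. It is defined over $\A$. For $u\in U_b(\A)$, let $b^u$ denote the algebraic flow $b^u_t=ub_tu^{-1}$. We have
\begin{equation}\label{eq:asymptotic}
b^u_{-t}=c_tb_{-t},\quad\text{where}\ c_t=u\,(b_{-t}u^{-1}b_t)\in U_b(\R)\ \text{is bounded for}\ t\ge0.
\end{equation}
Hence $b$ and $b^u$ give the same numbers $e(W)$, and $b^u$ is semistable if $b$ is. Also $U_{b^u}=U_b$.

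\begin{lemma}\label{lem:product}
If $b'$ and $b''$ are semistable algebraic flows in $G$, then $b_t=(b'_t,b''_t)$ is a semistable algebraic flow in $G\times G$.
\end{lemma}

\begin{proof}
A rational representation of $G\times G$ embeds in a finite direct sum of copies of $\Q[G]\otimes\Q[G]$. So it embeds in $V'\otimes V''$ for some rational representations $V',V''$ of $G$. Let $v$ be a non-zero element of $V'(\Z)\otimes V''(\Z)$. Choose a Minkowski reduced basis $(e_i)$ of the lattice $b'_{-t}V'(\Z)$ and write $b_{-t}v=\sum_ie_i\otimes w_i$ with $w_i\in b''_{-t}V''(\Z)$. A reduced basis is almost orthogonal, with constants depending only on the dimension. Therefore
$$\Vert b_{-t}v\Vert\gg\max_i\Vert e_i\Vert\,\Vert w_i\Vert\ge e^{-o(t)}$$
by Proposition~\ref{prop:minimum}. If $b_{-t}v$ tended to $0$, it would do so exponentially fast, which is therefore impossible.
\end{proof}

\subsection{The Main Technical Results}
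The first step of the next proof uses a device of Kempf \cite[Lemma~1.1]{Ke}. The second step is a real form of \cite[Theorem~3.3]{BMRT}, for which we give a direct argument.

\begin{proposition}\label{prop:fixed}
Let $b$ be a semistable algebraic flow in $L$ and let $\omega$ be a rational vector in a rational representation $V$ of $L$. If $b_{-t}\omega$ is bounded for $t\ge0$, then there is $u\in U_b(\A)$ such that $b^u$ fixes $\omega$.
\end{proposition}

\begin{proof}
Since $b$ is diagonalizable over $\R$, the limit $\omega_0=\lim_{t\to+\infty}b_{-t}\omega$ exists. It is the component of $\omega$ in the space of $b$-fixed vectors, so $\omega_0\in V(\A)$. Let $\cO$ be the orbit of $\omega$ under the algebraic group $L$. It is a smooth locally closed subvariety of $V$. Its boundary $\partial\cO=\overline{\cO}\setminus\cO$ is closed, $L$-invariant and defined over $\Q$. Clearly $\omega_0\in\overline{\cO}$.

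We first show that $\omega_0\in\cO$. Assume that $\omega_0\in\partial\cO$. Choose a polynomial over $\Q$ that vanishes on $\partial\cO$ but not at $\omega$. Its translates by $L$ span a rational representation $E$, all of whose elements vanish on $\partial\cO$. Evaluation defines an $L$-equivariant polynomial map $\Psi:V\to E^*$ over $\Q$ with $\Psi(\omega)\ne0$ and $\Psi(\omega_0)=0$. Then
$$b_{-t}\Psi(\omega)=\Psi(b_{-t}\omega)\longrightarrow\Psi(\omega_0)=0,$$
contradicting the semistability of $b$.

We now show that $\omega\in U_b(\R)\omega_0$. The Lie algebra of the stabilizer of $\omega_0$ is invariant under $\Ad(b_t)$. Let $\fm$ be an invariant complement to it in $\Lie L(\R)$. The map $\phi(Y)=\exp(Y)\omega_0$ sends a neighbourhood of $0$ in $\fm$ diffeomorphically onto a neighbourhood of $\omega_0$ in the submanifold $\cO(\R)$ of $V(\R)$. It satisfies
$$b_{-s}\phi(Y)=\phi(\Ad(b_{-s})Y)\quad\text{for}\ s\in\R\ \text{and}\ Y\in\fm.$$
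For some $t_0$ and all $t\ge t_0$, we may write $b_{-t}\omega=\phi(Y_t)$, where $Y_t$ lies in the above neighbourhood of $0$, depends continuously on $t$, and tends to $0$. As $\phi$ is injective there, the function $t\mapsto\Ad(b_t)Y_t$ is locally constant. So it equals a constant $Y$. Since $\Ad(b_{-t})Y\to0$, we have $\exp(Y)\in U_b(\R)$. Moreover $\omega=b_t\phi(Y_t)=\exp(Y)\omega_0$.

Finally, the conditions $u\in U_b$ and $u\omega_0=\omega$ define a variety over the real closed field $\A$. It has a real point, so it has a point $u$ over $\A$. Since $b$ fixes $\omega_0$, the flow $b^u$ fixes $\omega$.
\end{proof}

An eigenform $f$ of weight $\kappa$ can have $\kappa_W(f)<\kappa$. In that case $f(b_{-t_n}v_n)$ is exponentially small without being zero. The next result removes this possibility by a change of flow.

\begin{proposition}\label{prop:key}
Let $b$ be a semistable algebraic flow in $L$ and let $V$ be a rational representation of $L$. Let $(v_n)$ be a sequence in $V(\Z)\setminus\{0\}$ that fills $W$, let $t_n\to+\infty$, and assume that $\Vert b_{-t_n}v_n\Vert\le e^{o(t_n)}$. Then there is $u\in U_b(\A)$ with the following properties:
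\begin{itemize}
\item[(i)] The flow $b^u$ fixes $\omega_W$.
\item[(ii)] Every eigenform $f$ of $b^u$ either vanishes on $W$ or satisfies $|f(b^u_{-t_n}v_n)|=e^{o(t_n)}$.
\end{itemize}
\end{proposition}

\begin{proof}
Proposition~\ref{prop:growth} and semistability give $e(W)=0$. Hence $\omega_W$ has no component that is expanded by $b_{-t}$, and $b_{-t}\omega_W$ is bounded for $t\ge0$. Proposition~\ref{prop:fixed} gives $u$ satisfying (i).

By (i), the space $W(\R)$ is invariant under $b^u$. So an eigenform $f$ of $b^u$ of weight $\kappa$ restricts to an eigenform of weight $\kappa$ on $W$. If this restriction is non-zero, it is not a combination of eigenforms of smaller weights. Thus $\kappa_W(f)=\kappa$, where $\kappa_W$ is now computed for $b^u$. By \eqref{eq:asymptotic}, Proposition~\ref{prop:growth} applies to $b^u$. It gives $|f(v_n)|=e^{(\kappa+o(1))t_n}$, which is (ii).
\end{proof}

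\section{Proof of Theorem~\ref{thm:separation} and Theorem~\ref{thm:Zariski}}\label{sec:main}

For an integer $D\ge1$, let $V_D$ be the dual of the space of polynomials over $\Q$ of degree at most $D$ in the entries of an $N\times N$ matrix. Linear forms on $V_D$ are such polynomials. For a matrix $x$, let $\ev(x)\ne0$ be evaluation at $x$. The group $G\times G$ acts on matrices by $(g_1,g_2)\cdot x=g_1xg_2^{-1}$. This makes $V_D$ a rational representation of $G\times G$ for which $\ev$ is equivariant. The entries of the elements of $\Gamma$ have bounded denominators, so we may choose a lattice $V_D(\Z)$ containing $\ev(\Gamma)$.

\subsection{Proof of Theorem~\ref{thm:separation}}
Assume that the theorem is false. Then there are $\gamma_n\in\Gamma$, $H_n\in\cC$, $H'_n\in\fa^+$ and $z_n\in Z(\R)$ such that $\tau_n=\Vert H_n\Vert+\Vert H_n'\Vert\to\infty$ and
\begin{equation}\label{eq:counter}
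k_n:=\exp(-H_n)g^{-1}\gamma_nh\exp(H'_n)\in\Omega\setminus Z(\R),\qquad\Vert k_n-z_n\Vert<e^{-\epsilon\tau_n}.
\end{equation}
Passing to a subsequence, we may assume that $H_n/\tau_n\to H\in\cC$ and $H_n'/\tau_n\to H'\in\fa^+$. Define
$$b'_t=g\exp(tH)g^{-1},\qquad b''_t=h\exp(tH')h^{-1},\qquad b_t=(b'_t,b''_t).$$
Then
\begin{equation}\label{eq:xn}
x_n:=b'_{-\tau_n}\gamma_nb''_{\tau_n}=g\exp(H_n-\tau_nH)\,k_n\exp(\tau_nH'-H'_n)\,h^{-1}.
\end{equation}
The two exponentials on the right lie in $B(\R)$ and have norm $e^{o(\tau_n)}$. In particular $\Vert x_n\Vert\le e^{o(\tau_n)}$.

The flow $b'$ is semistable by hypothesis. We claim that $b''$ is semistable too. Otherwise some non-zero rational vector $v$ satisfies $\Vert b''_{-t}v\Vert\ll e^{-\delta t}$ for $t\ge0$, with $\delta>0$. The vectors $\gamma_nv$ are non-zero and lie in a fixed lattice, and
$$\Vert b'_{-\tau_n}\gamma_nv\Vert=\Vert x_nb''_{-\tau_n}v\Vert\le e^{(-\delta+o(1))\tau_n}.$$
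This contradicts Proposition~\ref{prop:minimum} for $b'$. By Lemma~\ref{lem:product}, the flow $b$ is therefore semistable in $G\times G$.

Choose $D$ such that $gZh^{-1}$ is the zero set of polynomials of degree at most $D$. Let $\cI$ be the space of all polynomials over $\A$ of degree at most $D$ that vanish on $gZh^{-1}$. Passing to a further subsequence, we may assume that the vectors $v_n=\ev(\gamma_n)$ fill a subspace $W$ of $V_D$. We have $b_{-\tau_n}v_n=\ev(x_n)$, so Proposition~\ref{prop:key} applies with $t_n=\tau_n$. Let $u\in U_b(\A)$ be the element that it provides.

Since $H,H'\in\fa^+$, both $b$ and $U_b$ are contained in
$$Q:=gBg^{-1}\times hBh^{-1}.$$
Hence so is $b^u$. The group $Q$ preserves $gZh^{-1}$ because $BZB=Z$. So $\cI\otimes_\A\R$ is invariant under $b^u$, and $\cI$ has a basis consisting of eigenforms of $b^u$. As $k_n\notin Z(\R)$, we have $\gamma_n\notin gZh^{-1}$. Thus some member $f$ of this basis does not vanish on $W$. Proposition~\ref{prop:key}(ii) gives
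\begin{equation}\label{eq:not small}
|f(b^u_{-\tau_n}\cdot\gamma_n)|=e^{o(\tau_n)}.
\end{equation}

On the other hand, \eqref{eq:asymptotic} and \eqref{eq:xn} show that $b^u_{-\tau_n}\cdot\gamma_n=gp_nk_np'_nh^{-1}$, where $p_n,p_n'\in B(\R)$ have norm $e^{o(\tau_n)}$. The polynomial $f$ vanishes at $gp_nz_np'_nh^{-1}$. Both of these matrices have norm at most $e^{o(\tau_n)}$, and by \eqref{eq:counter} their distance is at most $e^{(-\epsilon+o(1))\tau_n}$. Hence
$$|f(b^u_{-\tau_n}\cdot\gamma_n)|\le e^{(-\epsilon+o(1))\tau_n},$$
which contradicts \eqref{eq:not small}. \qed

\subsection{Proof of Property (i) of Theorem~\ref{thm:Zariski}}
Let $b_t=ga_tg^{-1}$. Consider the pairs $(\omega,u)$ in which $\omega$ is a rational vector in a rational representation of $G$, $u\in U_b(\A)$, and $b^u$ fixes $\omega$. The trivial representation gives one such pair. Choose a pair for which the stabilizer $\tilde M$ of $\omega$ has the least dimension. Let $M$ be the identity component of $\tilde M$ and let $g'=ug$. Then $g'a_tg'^{-1}=b^u_t\in M(\R)$ and $a_{-t}g^{-1}g'a_t=g^{-1}(b_{-t}ub_t)g\to1$.

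If $\gamma\in\Gamma\cap ga_t\Omega$ with $t\ge0$, then $b_{-t}\gamma\in g\Omega$. By \eqref{eq:asymptotic}, the matrix $b^u_{-t}\gamma$ lies in a fixed compact subset of $G(\R)$. Hence the vectors
$$\gamma^{-1}\omega=(b^u_{-t}\gamma)^{-1}\omega\qquad(\gamma\in\cR)$$
are bounded. They lie in a lattice, so there are finitely many of them. Thus $\cR$ meets finitely many cosets $\tilde M\gamma$, and hence finitely many cosets $M\gamma$.

\subsection{Proof of Property (ii) of Theorem~\ref{thm:Zariski}}
Take an infinite subset of $\cR\cap M\gamma_0$. Among its infinite subsets, choose one whose Zariski closure $Y$ is minimal, and list it as $(\gamma_n)$. Every infinite subsequence is then dense in $Y$. It suffices to prove that $Y=M\gamma_0$.

Choose $t_n\ge0$ with $\gamma_n\in ga_{t_n}\Omega$. Since $\Gamma$ is discrete, $t_n\to\infty$. Choose $D$ such that $Y$ is the zero set of polynomials of degree at most $D$, and let $G$ act on $V_D$ through left multiplication. Let $W\subseteq V_D$ be the annihilator of the polynomials that vanish on $Y$. The sequence $\ev(\gamma_n)$ fills $W$, and a complex matrix $x$ lies in $Y$ if and only if $\ev(x)\in W(\C)$.

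The vectors $b_{-t_n}\ev(\gamma_n)$ are bounded. By Proposition~\ref{prop:key}(i), there is $u'\in U_b(\A)$ such that $b^{u'}$ fixes $\omega_W$. By the choice of $\tilde M$, the stabilizer $M'$ of $\omega_W$ satisfies $\dim M'\ge\dim M$. Now $M'$ preserves $W$, so it preserves $Y$. Therefore
$$M'\gamma_1\subseteq Y\subseteq M\gamma_0.$$
Since $M\gamma_0$ is irreducible, comparing dimensions gives $Y=M\gamma_0$.

\subsection{Proof of Property (iii) of Theorem~\ref{thm:Zariski}}
Take $D\ge\deg f$, and let $W\subseteq V_D$ be the annihilator of the polynomials that vanish on $M\gamma_0$. The form $f$ is non-zero on $W$; put $\kappa=\kappa_W(f)$, computed for $b$. Consider any sequence $\gamma_n\in\Gamma\cap M\gamma_0\cap ga_{t_n}\Omega$ with $t_n\to+\infty$. Since $H\ne0$, we have $\Vert\gamma_n\Vert\to\infty$. By (ii), the sequence $\ev(\gamma_n)$ fills $W$. Proposition~\ref{prop:growth} and semistability give $e(W)=0$ and $|f(\gamma_n)|=e^{(\kappa+o(1))t_n}$. As the sequence was arbitrary, (iii) follows. \qed

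\section{Proof of Theorem~\ref{thm:Roth}}\label{sec:Roth}

Let $G$ have real rank one and let $\xi_0\in\partial X$ be the point whose stabilizer is $B(\R)$. A change of base point alters the logarithms of both sides of the upper bound in \eqref{eq:Roth} by bounded amounts, and this can be absorbed by decreasing $\epsilon$. So we may assume that $t\mapsto a_to$ is a unit speed geodesic tending to $\xi_0$ as $t\to+\infty$, where $a_t=\exp(tH_0)$ and $H_0\in\fa^+$. Let $\xi_-$ be its other endpoint. Write $\xi=g\xi_0$ and $\eta=h\xi_0$ with $g,h\in G(\A)$. In this section, implied constants depend only on $G$, $\Gamma$, $o$, $g$ and $h$.

\subsection{From boundary points to trajectories}
We use three standard facts about the Gromov hyperbolic space $X$; see \cite[Chapter~III.H]{BH}. Let $p\in X$ and $x,y,z\in X\cup\partial X$, and write $[x,y]$ for the geodesic joining $x$ to $y$.
\begin{itemize}
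\item[(H1)] $(x|y)_p=d(p,[x,y])+O(1)$.
\item[(H2)] $(x|z)_p\ge\min\{(x|y)_p,(y|z)_p\}-O(1)$.
\item[(H3)] The geodesics $[p,x]$ and $[p,y]$ stay within $O(1)$ of each other up to time $(x|y)_p$, and at that time they are within $O(1)$ of $[x,y]$.
\end{itemize}

For $\gamma\in\Gamma$ with $\gamma\eta\ne\xi$, define
\begin{equation}\label{eq:parameters}
t=(\xi|\gamma o)_o,\qquad s=d(o,\gamma o)-t,\qquad r=(\xi|\gamma\eta)_o-t,\qquad k=a_{-t}g^{-1}\gamma ha_s.
\end{equation}
Note that $t,s\ge0$.

\begin{lemma}\label{lem:geometry}
There are $C_0,c>0$ with the following property. If $r\ge\min\{C_0,s\}$, then $k$ and $a_{-r}ka_r$ lie in a fixed compact subset of $G(\R)$, and $\dist(k,B(\R))\ll e^{-cr}$.
\end{lemma}

\begin{proof}
Let $p=ga_to$. This point is within $O(1)$ of the point of $[o,\xi]$ at distance $t$ from $o$. By (H3), it is within $O(1)$ of both $[o,\gamma o]$ and $[\gamma o,\xi]$. Hence
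\begin{equation}\label{eq:centre}
d(p,\gamma o)=s+O(1)\quad\text{and}\quad(\gamma o|\xi)_p=O(1).
\end{equation}
Since $r\ge0$, (H3) also shows that $p$ is within $O(1)$ of $[o,\gamma\eta]$. Moving the base point from $o$ to $p$ along both rays gives
\begin{equation}\label{eq:overlap}
(\xi|\gamma\eta)_p=r+O(1).
\end{equation}

We claim that $(\gamma o|\gamma\eta)_p=O(1)$. By (H2),
$$(\gamma o|\xi)_p\ge\min\{(\gamma o|\gamma\eta)_p,(\gamma\eta|\xi)_p\}-O(1).$$
If $C_0$ is large enough and $r\ge C_0$, the claim follows from \eqref{eq:centre} and \eqref{eq:overlap}. If $r<C_0$, then $s\le r<C_0$, and the claim holds because $d(p,\gamma o)=O(1)$.

By (H1) and \eqref{eq:centre}, the point $p$ is within $O(1)$ of the point of $[\gamma o,\gamma\eta]$ at distance $s$ from $\gamma o$. The latter is within $O(1)$ of $\gamma ha_so$. So $d(o,ko)=O(1)$, and $k$ lies in a fixed compact set because $G(\R)$ acts properly on $X$. This proves the lemma when $r$ is bounded. From now on, let $r$ be large.

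Applying the isometry $(ga_t)^{-1}$ to \eqref{eq:overlap} gives $(\xi_0|k\xi_0)_o=r+O(1)$. By (H3), the point $q=a_ro$ is within $O(1)$ of $[o,k\xi_0]$, so $(o|k\xi_0)_q=O(1)$. Since $(o|\xi_-)_q=r$ is large, (H2) gives $(\xi_-|k\xi_0)_q=O(1)$. In other words, $a_{-r}k\xi_0$ lies in a fixed compact subset of $\partial X\setminus\{\xi_-\}$.

Let $U^-$ be the unipotent radical of the stabilizer of $\xi_-$. By the Bruhat decomposition, $w\mapsto w\xi_0$ is a homeomorphism from $U^-(\R)$ onto $\partial X\setminus\{\xi_-\}$. Hence $a_{-r}k\xi_0=w\xi_0$ with $w\in U^-(\R)$ bounded. This means that
$$k=(a_rwa_{-r})\,y\quad\text{for some}\ y\in B(\R).$$
We have $\Vert a_rwa_{-r}-1\Vert\ll e^{-cr}$ for a constant $c>0$. So $y$ is bounded and $\Vert k-y\Vert\ll e^{-cr}$. Finally, $a_{-r}ka_r=w\,(a_{-r}ya_r)$ is bounded because $H_0\in\fa^+$.
\end{proof}

\subsection{End of the proof}
Assume that \eqref{eq:Roth} has infinitely many solutions $\gamma$. In the notation \eqref{eq:parameters}, it reads $r>\epsilon(t+s)$. As $\Gamma$ acts properly on $X$, we have $t+s=d(o,\gamma o)\to\infty$ along these solutions. For all but finitely many of them, Lemma~\ref{lem:geometry} shows that $k$ is bounded and that
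\begin{equation}\label{eq:close}
\dist(k,B(\R))\ll e^{-c\epsilon(t+s)}.
\end{equation}
Also $k\notin B(\R)$, since $\gamma\eta\ne\xi$.

We recall two facts about lattices of rank one \cite{GR}. A geodesic ray whose endpoint is not a parabolic fixed point returns to a compact subset of $\Gamma\backslash X$ at arbitrarily large times. There is a $\Gamma$-invariant family of pairwise disjoint horoballs, one centred at each parabolic fixed point.

Suppose that $\xi$ is not parabolic. Then $(g,H_0)$ is semistable by Remark~\ref{rem:semistable}. Theorem~\ref{thm:separation}, applied with $Z=B$, $H=tH_0$ and $H'=sH_0$, contradicts \eqref{eq:close}.

Suppose that $\eta$ is not parabolic. The matrix $k^{-1}=a_{-s}h^{-1}\gamma^{-1}ga_t$ is also bounded, lies outside $B(\R)$, and satisfies \eqref{eq:close}. We obtain the same contradiction with the roles of $g$ and $h$ exchanged.

Suppose finally that both points are parabolic. Then $ga_{t+r}o$ lies at depth at least $r-O(1)$ in the horoball centred at $\xi$. Likewise, $\gamma ha_{s+r}o$ lies at depth at least $r-O(1)$ in the horoball centred at $\gamma\eta$. The distance between these two points is $d(o,a_{-r}ka_ro)=O(1)$ by Lemma~\ref{lem:geometry}. Since the horoballs are disjoint, $r=O(1)$. This contradicts $r>\epsilon(t+s)\to\infty$. \qed

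\section{Proof of Corollary~\ref{cor:vectors} and Corollary~\ref{cor:products}}

\subsection{Proof of Corollary~\ref{cor:vectors}}
Let $G=\SL_{m+1}$, let $\Gamma=\SL_{m+1}(\Z)$, and let $B$ be the upper triangular subgroup. Put
$$H_0=\operatorname{diag}(m,-1,\ldots,-1),\qquad g=\begin{pmatrix}1&0\\ \alpha&I_m\end{pmatrix},\qquad h=\begin{pmatrix}1&0\\ \beta&I_m\end{pmatrix},$$
and $a_t=\exp(tH_0)$. Then $\Lambda_\alpha(t)=a_{-t}g^{-1}\Z^{m+1}$ and $\Lambda_\beta(s)=a_{-s}h^{-1}\Z^{m+1}$.

By Schmidt's theorem on simultaneous approximation \cite[Chapter~VI]{Sc}, for every $\delta>0$ we have $\Vert p-q\alpha\Vert\gg|q|^{-1/m-\delta}$ whenever $p\in\Z^m$ and $q\in\Z\setminus\{0\}$. So the first minimum of $\Lambda_\alpha(t)$ is at least $e^{-o(t)}$. By Minkowski's second theorem, this unimodular lattice has a basis of vectors of norm at most $e^{o(t)}$. Remark~\ref{rem:semistable} shows that $(g,H_0)$ is semistable.

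If $\Lambda_\alpha(t)=k\Lambda_\beta(s)$ with $k$ close to $1$, then $k=a_{-t}g^{-1}\gamma ha_s$ for some $\gamma\in\Gamma$. Let $Z$ be the stabilizer of the line spanned by the first basis vector. It contains $B$, and $\dist(k,Z(\R))\le\Vert k-1\Vert$. Apply Theorem~\ref{thm:separation} with $\cC=[0,\infty)H_0$. When $t+s$ is large, it gives $k\in Z(\R)$. Hence $g^{-1}\gamma h\in Z(\R)$, which says that $\gamma[1:\beta]=[1:\alpha]$. \qed

\subsection{Proof of Corollary~\ref{cor:products}}
The chamber $\fa^+$ is generated by elements $H_1,\ldots,H_m$ such that $\exp(tH_i)$ translates a geodesic of $X_i$ at unit speed and acts trivially on the other factors. Let $P_i\supseteq B$ be the stabilizer of the forward endpoint of this geodesic. It is a parabolic subgroup defined over $\A$. Let $g,h\in G(\A)$ represent $\xi,\eta$.

For a solution $\gamma$, define $t_i,s_i,r_i$ in $X_i$ as in \eqref{eq:parameters}, using the base point $o_i$. The hypothesis gives
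$$r_i>s_i+\epsilon(t_i+s_i)\quad\text{for}\ 1\le i\le m.$$
Put $H=\sum_it_iH_i$, $H'=\sum_is_iH_i$ and $k=\exp(-H)g^{-1}\gamma h\exp(H')$. The proof of Lemma~\ref{lem:geometry} applies to the action on each $X_i$; the fixed distance from $o_i$ to the axis of $\exp(tH_i)$ only affects the $O(1)$ terms. It shows that $d_i(o_i,ko_i)=O(1)$ for every $i$, so that $k$ is bounded, and then that $\dist(k,P_i(\R))\ll e^{-cr_i}$.

Choose $i$ such that $t_i+s_i$ is largest. Then $r_i\gg\epsilon(\Vert H\Vert+\Vert H'\Vert)$. Moreover $k\notin P_i(\R)$, because $\gamma\eta_i\ne\xi_i$. Since $\Gamma$ is cocompact, Theorem~\ref{thm:separation} applies with $\cC=\fa^+$ and $Z=P_i$. It shows that $\Vert H\Vert+\Vert H'\Vert$ is bounded. So every $d_j(o_j,\gamma o_j)$ is bounded, and there are finitely many possibilities for $\gamma$. \qed

\end{document}
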